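\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\def\qed{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\Po}{{\mathtt P}_{\!\omega}}
\newcommand{\Capa}{\mathop{\rm Cap}\nolimits}
\newcommand{\step}[2]{\medskip\noindent Step #1: \emph{#2}}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{df}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}

\title{Critical branching random walks in a planar\\
KPZ environment have finite mean lifetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider oriented branching random walks in an i.i.d.\ environment
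on~$\Z^2$, at and near the threshold of global survival. We assume that
the first moments belong to the KPZ universality class, which is known
for inverse-gamma mean offspring numbers. At the threshold, the annealed
probability of surviving $n$ generations is $n^{-\delta+o(1)}$, and our
main result is that the universal exponent satisfies $1<\delta<4/3$.
Hence Kolmogorov's law $1/n$ fails, and the critical process has a finite
mean extinction time. At distance~$\eps$ above the threshold, the survival
probability is $\eps^{\beta+o(1)}$ with $\beta=3\delta/2\in(3/2,2)$.
The inequality $\delta>1$ comes from a Lyapunov function for the directed
landscape with an absorbing wall: the capacity of the population profile
for the three-dimensional Bessel process.
\end{abstract}

\section{Introduction}
Attach an offspring distribution to each site of~$\Z^2$, independently and
once and for all, and put one particle at the origin. In each generation,
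every particle is replaced by children placed one step up or one step to
the right, according to the distribution at its site. This is a branching
random walk in random environment (BRWRE). It never survives locally, but
it survives globally when a fertility parameter~$\lambda$ exceeds a
threshold~$\lambda_c$. We ask how fast it dies at~$\lambda_c$, and how the
survival probability vanishes as $\lambda\downarrow\lambda_c$.

For nearest-neighbour BRWRE on~$\Z$, the threshold was found by Gantert,
M\"uller, Popov and Vachkovskaia~\cite{GMPV}. They reduce global survival
to that of a single-type branching process in random environment. No such
reduction exists in the plane, where lines of descent can go round bad
regions. Reading the diagonal as time turns our process into a BRWRE in a
space-time environment, as in~\cite{BGK}. For that model, under
integrability assumptions, Comets and Yoshida~\cite{CY} located the
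threshold through the free energy of a directed polymer. Garet and
Marchand~\cite{GM} proved extinction at the threshold, without a rate.

Two classical answers serve for comparison. A critical Galton-Watson
process with finite variance survives $n$ generations with probability of
order $n^{-1}$. For a single type in an i.i.d.\ environment the order
is~$n^{-1/2}$, see~\cite{Ko,GK}. In both cases the mean extinction time is
infinite. Slightly above criticality one has Haldane's linear law, whose
version in random environment is studied in~\cite{BK}. Our main result,
Theorem~\ref{main}, shows that in the plane the disorder makes critical
extinction \emph{faster}, by a power of~$n$, than in the homogeneous case.
We also obtain the law of the quenched survival probability on the scale
of exponents (Theorem~\ref{quenched}).

The problem has a second reading. The logarithm of the quenched survival
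probability is a growing interface that cannot rise above~$0$. Physicists
study such interfaces under the names of multiplicative noise and
nonequilibrium wetting. The relation $\beta=3\delta/2$ belongs to the
scaling theory of~\cite{GMT,TGM}, and simulations~\cite{KKKGH} give
$\delta\approx1.18$. The value of~$\delta$ does not follow from the KPZ
exponents, and we know of no published proof that it lies on either side
of~$1$.

The key to $\delta>1$ is as follows. Think of the logarithm of the number
of particles as a profile, which is erased wherever it becomes negative.
Measure its size by the mass of the three-dimensional Bessel paths that
hit it. We show that this capacity loses on average at least a constant
per unit of time, however large the profile is and however many pieces
it has (Theorem~\ref{capacity}). Since it stays nonnegative, the expected
lifetime is bounded by a multiple of the initial capacity. The other
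inequality, $\delta<4/3$, comes from the Brownian pursuit problem
of~\cite{BG}.

We do not determine~$\delta$. Also, our Condition~U below is only
conjectured for general environments. For inverse-gamma means it is a
consequence of~\cite{Se,BSS} and of the preprint~\cite{Zh}.

\section{Formal description of the model and main results}
For $z=(z_1,z_2)\in\Z^2$, call $t(z)=z_1+z_2$ the \emph{level} of~$z$ and
put $x(z)=(z_1-z_2)/2$. The environment $\omega=(\omega_z,z\in\Z^2)$ is an
i.i.d.\ family of probability measures on $\{0,1,2,\ldots\}^2$. A particle
at~$z$ draws $v=(v_1,v_2)$ from~$\omega_z$, independently of all other
particles, and is replaced by $v_i$ particles at $z+e_i$, $i=1,2$. Write
$|v|=v_1+v_2$. The process starts from one particle at~$0$. Its quenched
law is~$\Po$, and $\ZZ_n$ is the size of generation~$n$. The symbols
$\IP,\IE$ refer to the environment and to auxiliary randomness. The law
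of~$\omega$ depends on a parameter $\lambda>0$ in the following way.

\medskip\noindent
\textbf{Condition~M.} There are a constant $K\ge1$ and positive random
variables~$Y_z$, with $K$ and the law of~$Y_z$ independent of~$\lambda$,
such that
\[
 \sum_v\omega_z(v)v_1=\sum_v\omega_z(v)v_2=\lambda Y_z,\qquad
 \sum_v\omega_z(v)|v|(|v|-1)\le K(\lambda Y_z)^2 .
\]

For example, $v_1$ and $v_2$ may be independent Poisson variables with
mean $\lambda Y_z$. Given $\lambda_c>0$, let $Z(z,y)$ be the sum, over
up-right paths from~$z$ to~$y$, of the product of $\lambda_cY_w$ over the
sites $w\neq y$ of the path. Put $\eps=\ln(\lambda/\lambda_c)$. Then a
particle at~$z$ has on average $e^{\eps(t(y)-t(z))}Z(z,y)$ descendants
at~$y$.

Let $\LL(x,s;y,t)$, $s<t$, be the directed landscape of Dauvergne, Ortmann
and Vir\'ag~\cite{DOV}. The properties we use are listed at the beginning
of Section~\ref{s_proofs}.

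\medskip\noindent
\textbf{Condition~U.} There are positive constants $\lambda_c,c,C,\sigma,h$
with the following properties.
\begin{itemize}
\item[(U1)] If $t=t(y)\ge1$, $x=x(y)\in[-t/4,t/4]$ and $r\ge0$, then
\[
 \IP\Big[-\frac{Cx^2}{t}-rt^{1/3}\le\ln Z(0,y)\le-\frac{cx^2}{t}+rt^{1/3}\Big]
 \ge1-Ce^{-cr}.
\]
\item[(U2)] For even~$\tau$ put $\sigma_\tau=\sigma\tau^{2/3}$ and
$h_\tau=h\tau^{1/3}$. Let $z,z'$ be the sites of levels $0,\tau$ with
$x(z)=\lfloor\sigma_\tau x\rfloor$ and $x(z')=\lfloor\sigma_\tau x'\rfloor$.
As $\tau\to\infty$, the function $(x,x')\mapsto h_\tau^{-1}\ln Z(z,z')$
converges in law to $\LL(x,0;x',1)$, uniformly on compact sets.
\end{itemize}

\begin{rmk}\label{gamma}\rm
Suppose that $1/Y_z$ has the Gamma distribution with any shape $\theta>0$
and scale~$1$. Then Condition~U holds with $\lambda_c=e^{\psi(\theta/2)}$,
where $\psi=\Gamma'/\Gamma$. Indeed, by~\cite{Se} the first-order term of
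$\ln Z(0,y)$ is
\[
 t(y)\psi(\theta/2)+\min_{0<\rho<\theta}\{-y_1\psi(\rho)-y_2\psi(\theta-\rho)\},
\]
which lies between $-Cx^2/t$ and $-cx^2/t$. By statements 3.6 and~3.8
of~\cite{BSS}, a deviation of $rt^{1/3}$ from it, of either sign, has
probability at most $C\exp(-c\min(r^{3/2},rt^{1/3}))$, uniformly in
directions away from the axes. This gives~(U1).

Zhang~\cite{Zh} proves that the rescaled free energy converges to~$\LL$
locally uniformly in all four variables; see also~\cite{VW} for fixed
times. The endpoints there move along rows. Moving them along levels
changes the rescaled times by $O(\tau^{-1/3})$, so (U2) follows from the
continuity of~$\LL$.
\end{rmk}

\begin{theo}\label{main}
There is a universal constant $\delta$ with
\[
 1<\delta<\frac43
\]
such that the following holds under Conditions M and~U. The process dies
out a.s.\ if $\lambda\le\lambda_c$, and survives with positive probability
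for $\IP$-a.a.~$\omega$ if $\lambda>\lambda_c$. Moreover,
\begin{itemize}
\item if $\lambda=\lambda_c$, then $\IE\,\Po[\ZZ_n>0]=n^{-\delta+o(1)}$
as $n\to\infty$; in particular, the extinction time has finite annealed
mean;
\item as $\lambda\downarrow\lambda_c$,
$\IE\,\Po[\ZZ_n>0\mbox{ for all }n]=(\lambda-\lambda_c)^{3\delta/2+o(1)}$.
\end{itemize}
\end{theo}

These averages are carried by rare environments. To treat both regimes
together, put
\begin{equation}\label{regimes}
 (\nu,u)=\begin{cases}
 \big(n,\ \Po[\ZZ_n>0]\big)&\text{if }\lambda=\lambda_c,\\
 \big(\eps^{-3/2},\ \Po[\ZZ_n>0\text{ for all }n]\big)&\text{if }\lambda>\lambda_c.
 \end{cases}
\end{equation}

\begin{theo}\label{quenched}
Assume Conditions M and~U. In either regime, as $\nu\to\infty$,
\[
 \IP\big[u\ge\exp(-\nu^{s/3})\big]=\nu^{-(1-s)\delta+o(1)}
 \qquad\text{for every }s\in(0,1).
\]
For $s>1$ this probability tends to~$1$.
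\end{theo}

The constant~$\delta$ is a persistence exponent of the directed landscape.

\begin{df}
A \emph{chain} is a sequence of real numbers $x_0,\ldots,x_T$. Its
\emph{partial sums} are $S_j=\sum_{i=1}^j\LL(x_{i-1},i-1;x_i,i)$. Let
$\EE_T$ be the event that some chain with $|x_0|\le1$ has $S_j\ge-1$ for
all $j\le T$, and let $p(T)=\IP[\EE_T]$.
\end{df}

We shall see that $p(T)=T^{-\delta+o(1)}$, so the bounds on~$\delta$ come
from the next result.

\begin{theo}\label{landscape}
There is $c>0$ such that $T^{-4/3+c}\le p(T)\le T^{-1-c}$ for all
large~$T$.
\end{theo}

We now introduce the Lyapunov function behind the upper bound. All
Brownian motions have variance~$2$ per unit length. A Bessel process is
the norm of a three-dimensional Brownian motion. Let $\mu$ be the measure
on paths $R:\R\to(0,\infty)$ under which $R(0)$ has distribution $r^2\,dr$
and the two halves of~$R$ are conditionally independent Bessel processes.
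Since $r^2\,dr$ is reversible, $\mu$ is translation invariant.

\begin{df}
For an upper semicontinuous $g:\R\to[-\infty,\infty)$, put
\begin{align*}
 \Capa(g)&=\mu\{R:\ R(x)\le g(x)\text{ for some }x\},\\
 g^*(y)&=\sup_x\{g(x)+\LL(x,0;y,1)\}.
\end{align*}
We call $g$ a \emph{profile} if its \emph{support} $\{g>-\infty\}$ is
compact and nonempty.
\end{df}

A quantity is called \emph{negligible} if it is $O(T^{-k})$ for every~$k$.

\begin{theo}\label{capacity}
There is a negligible sequence $\epsilon_T$ with the following property.
If $T$ is large and the profile~$g$ is supported in $[-T,T]$, with
$\ln^4T\le g\le T$ on its support, then
\[
 \IE\Capa(g^*)\le\Capa(g)-\frac13+\epsilon_T .
\]
\end{theo}

\section{Proofs}\label{s_proofs}
We prove Theorem~\ref{capacity}, then Theorem~\ref{landscape}, and finally
Theorems \ref{main} and~\ref{quenched}. Constants $c,C$ may change from
line to line. We use the following known facts.

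\begin{itemize}
\item[(L1)] \cite{DOV} The function $\LL$ is continuous, its restrictions
to disjoint time intervals are independent, and
\[
 \LL(x,r;y,t)=\max_z\{\LL(x,r;z,s)+\LL(z,s;y,t)\}\qquad(r<s<t).
\]
Its law is invariant under translations, reflection, time reversal, and
the scaling of height, space and time by $a,a^2,a^3$. The process
$\LL(0,0;y,1)+y^2$ is the stationary Airy$_2$ process, whose one-point law
has full support.
\item[(L2)] \cite[Corollary~10.7]{DOV} There is a random variable $\Xi$
with $\IP[\Xi>r]\le Ce^{-cr^{3/2}}$ such that, for all $x,y$ and
$0\le s\le t-1$,
\[
 \Big|\LL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|
 \le\Xi\,(t-s)^{1/3}\ln^2(2+|x|+|y|+t).
\]
\item[(L3)] \cite{MQR,BuSS} If $W$ is a two-sided Brownian motion
independent of~$\LL$, then
\begin{equation}\label{V}
 V(x)=\max_y\{\LL(x,0;y,1)+W(y)\}
\end{equation}
has Brownian increments. Also, $\LL$ is mixing under spatial
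translations~\cite{BuSS,HP}.
\item[(L4)] \cite[Theorem~1.1]{CHH} The law of the increments of
$y\mapsto\LL(0,0;y,1)$ on $[-1,1]$ has a density with respect to that of
Brownian motion, and this density lies in every $L^p$, $p<\infty$.
\item[(L5)] Bounded increasing continuous functionals of
$\LL(\cdot,0;\cdot,1)$ on a compact set are positively correlated. This is
Harris' inequality for the weights of Remark~\ref{gamma}, passed to the
limit.
\end{itemize}
If $W(0)=0$, then $\IE V(0)=0$ in~\eqref{V}. Indeed, evolving for time~$2$
multiplies this mean by~$2$ according to~(L3), and by $2^{1/3}$ according
to scaling.

\subsection{Proof of Theorem~\ref{capacity}.}
For a profile~$g$ supported in $I=[a,b]$ and an independent Brownian
motion~$W$, put
\[
 X_-=\max(g+W)-W(a),\qquad X_+=\max(g+W)-W(b),
\]
\[
 M_I^g(\alpha,\beta)=\IE e^{\alpha X_-+\beta X_+}.
\]
If $g$ is random, this expectation averages over~$g$ too. Write
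$I^n=[a-n,b+n]$, so that
\begin{equation}\label{enlarge}
 M_{I^n}^g=e^{n(\alpha^2+\beta^2)}M_I^g .
\end{equation}
Let $g_n^*$ be equal to $g^*$ on~$I^n$ and to $-\infty$ elsewhere.

The next lemma is a form of the exponential identity of Rains~\cite{Ra}
and of Emrah, Janjigian and Sepp\"al\"ainen~\cite{EJS}. It also expresses
the linear evolution of the Brownian scattering transform of~\cite{MQR}.
We prove the version that we need.

\begin{lem}\label{l_exp}
As $n\to\infty$, locally uniformly in $(\alpha,\beta)\in{\mathbb C}^2$,
\[
 m_n:=e^{-n(\alpha^2+\beta^2)}M_{I^n}^{g_n^*}
 \longrightarrow e^{(\alpha^3+\beta^3)/3}M_I^g .
\]
\end{lem}

\noindent\emph{Proof.} Let $\Omega_n$ be the event that, for every
$x\in I$, all maximizers in~\eqref{V} are within distance~$n$ of~$x$.
Cover $I$ by unit intervals and use translation invariance and~(L2). This
gives
\begin{equation}\label{local}
 \IP[\Omega_n^c]\le C(1+|I|)e^{-cn^2}.
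\end{equation}
The same bound holds when $-W$ is a two-sided Bessel process with any
initial value, because only the oscillations of~$W$ matter.

On $\Omega_n$ we have $\max(g_n^*+W)=\max(g^*+W)$. By~(L2), these maxima
have exponential moments of all orders, uniformly in~$n$. So
\eqref{enlarge} and the Cauchy-Schwarz inequality give, on compact sets,
\begin{equation}\label{cauchy}
 |m_{n'}-m_n|\le C_g\,e^{Cn-cn^2}\qquad(n\le n'\le n+1).
\end{equation}
The limit therefore exists and is entire. It suffices to identify it for
real $\alpha,\beta$.

Assume $0\in I$ and $W(0)=0$. Put $d(x)=-2\alpha x^--2\beta x^+$ and
\[
 M(g)=\IE\exp\{(\alpha+\beta)\max(g+W+d)\}.
\]
By Girsanov's formula, $M^g_{[a',b']}=e^{\alpha^2|a'|+\beta^2b'}M(g)$
whenever $[a',b']\supset I$. So we have to show that
$M(g^*)=e^{(\alpha^3+\beta^3)/3}M(g)$.

By (L3) we may compute $M^g_{[a',b']}$ with $V$ in place of~$W$. As
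$\max(g+V)=\max(g^*+W)$,
\[
 M^g_{[a',b']}=\IE\Big[e^{-\alpha W(a')-\beta W(b')}\,
 e^{(\alpha+\beta)\max(g^*+W)}\,e^{-\alpha(V-W)(a')}\,e^{-\beta(V-W)(b')}\Big].
\]
Divide by $e^{\alpha^2|a'|+\beta^2b'}$. The first factor becomes a density
which adds to~$W$ the function~$d$, kept constant outside $[a',b']$. After
this change of measure, the other three factors are bounded in
every~$L^p$, by~(L2). As $b'\to\infty$, with probability tending to one,
$(V-W)(b')$ equals the translate by~$b'$ of
\[
 \xi_\beta=\max_y\{\LL(0,0;y,1)+W(y)-W(0)+2\beta y^-\}.
\]
The situation at~$a'$ is symmetric. The pair formed by $\LL$ and the
increments of~$W$ is mixing. Letting $b'\to\infty$ and then $a'\to-\infty$,
we obtain
\[
 M(g^*)=e^{\kappa(\alpha)+\kappa(\beta)}M(g),\qquad
 \kappa(\beta)=-\ln\IE e^{-\beta\xi_\beta}.
\]

To find~$\kappa$, take $g(0)=0$ with support $\{0\}$, so that $M(g)=1$.
Let $\alpha=s-\beta$. As $s\to0$,
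\[
 \kappa(s-\beta)+\kappa(\beta)
 =s\,\IE\max_y\{\LL(0,0;y,1)+W(y)-2\beta y\}+o(s)=s\beta^2+o(s).
\]
For the last equality, complete the square, and use the stationarity of
the Airy$_2$ process and $\IE V(0)=0$. The left side vanishes at $s=0$.
Thus $\kappa$ is odd and $\kappa'(\beta)=\beta^2$, so
$\kappa(\beta)=\beta^3/3$. \qed

Now let $g$ be as in the theorem, and put $\ell=\ln^2T$ and $A=\ell^2$.
For numbers, the sign $\approx$ means that the difference is negligible.
For functions of~$r$, it means that the difference is bounded by a
negligible multiple of $e^{-|r|/T^3}$. All such bounds are uniform in~$g$.

Let $P_v=e^{v\partial^2}$ and $U^t=e^{t\partial^3/3}$, with $U=U^1$. These
are Fourier multipliers on tempered distributions, and they preserve the
Schwartz class. The transpose of~$U$ is~$U^{-1}$. For $t>0$ the
convolution kernel of $U^tP_v$ is
\[
 k_{v,t}(r)=t^{-1/3}\exp\Big(\frac{2v^3}{3t^2}-\frac{rv}{t}\Big)
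 \mathop{\rm Ai}\big(t^{-4/3}v^2-t^{-1/3}r\big),
\]
and $k_{v,-t}(r)=k_{v,t}(-r)$. For $|t|\le1$ and $v\ge6$,
\begin{equation}\label{kernel}
 |k_{v,t}(r)|\le C\min\big(1,e^{Cv-|r|}\big),\qquad
 k_{v,t}(r)\ge-e^{-|r|}\,\mathbf 1\{|r|\ge v^2\}.
\end{equation}
The first bound follows from the Fourier integral, with the contour shifted
by $0$ or~$\pm1$. The second holds because $|\mathop{\rm Ai}|\le1$ and
$\mathop{\rm Ai}>0$ on $[0,\infty)$. In particular, $UP_\ell$ preserves the
relation~$\approx$.

\step{1}{Reduction to independent pieces.}
The closed $2\ell$-neighbourhood of the support of~$g$ has at most $T$
connected components. We call them \emph{zones}, and we call the closures
of the complementary intervals \emph{gaps}. Let $g_i$ be the part of~$g$ in
the $i$-th zone and $I_i$ the convex hull of its support, so that the zone
is $I_i^{2\ell}$. Put
\[
 \hat g_i=\max\big((g_i)^*_\ell,\ g_i-A/2\big),\qquad \hat g=\max_i\hat g_i .
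\]
The support of $\hat g_i$ is $I_i^\ell$, and $\hat g_i\ge A/2$ on the
support of~$g_i$. By~(L2), $\hat g_i=(g_i)^*_\ell$ outside an event of
negligible probability.

If $R$ hits $g^*$, and $\Omega_\ell$ holds for $W=-R$ and $I=[-T,T]$, then
$R$ hits~$\hat g$. The paths with $R(0)\le T^2$ have mass $T^6/3$. The
paths with $R(0)>T^2$ make a negligible contribution to $\IE\Capa(g^*)$, by
(L2) and Gaussian tails. So \eqref{local} shows that $\IE\Capa(g^*)$ exceeds
$\IE\Capa(\hat g)$ by at most a negligible amount.

For a fixed path~$R$, the events $\{\hat g_i<R\}$ are decreasing in~$\LL$.
By~(L5), making the $\hat g_i$ independent can only increase
$\IE\Capa(\hat g)$. From now on they are independent.

\step{2}{An intertwining relation in one zone.}
Fix a zone $[a,b]=I_i^{2\ell}$. Let $N(r,s)$ be the transition density,
from $(a,r)$ to $(b,s)$, of Brownian motion killed when it fails to be
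above~$g_i$. Let $\hat N$ be the expectation of the same kernel
for~$\hat g_i$. A subscript on~$U$ shows the variable on which it acts. We
claim that
\begin{equation}\label{intertwine}
 \big|U_s\hat N(r,s)-U_r^{-1}N(r,s)\big|\le\epsilon\,e^{-(|r|+|s|)/T^3}
 \quad\text{with $\epsilon$ negligible.}
\end{equation}

Let $\pi$ and $\hat\pi$ be the densities of $(X_-,X_+)$ on $[a,b]$ for
$g_i$ and~$\hat g_i$. They are Schwartz functions. Write $M$ and $\hat M$
for their Laplace transforms. The path $w-W$ stays above~$g_i$ exactly when
$w=\max(g_i+W)+v$ with $v>0$. Its endpoints are then $X_-+v$ and $X_++v$.
Hence
\[
 N(r,s)=\int_0^\infty\pi(r-v,s-v)\,dv,
\]
and the integral over all $v\in\R$ is the heat kernel. The same holds for
$\hat N$ and~$\hat\pi$.

The function $\Delta=U_s\hat\pi-U_r^{-1}\pi$ has Laplace transform
\[
 e^{-\beta^3/3}\big(\hat M-e^{(\alpha^3+\beta^3)/3}M\big).
\]
Consider it in the strip
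$|\mathrm{Re}\,\alpha|,|\mathrm{Re}\,\beta|\le T^{-2}$. There the
transforms of $g_i$ and $\hat g_i$ on~$I_i^\ell$ are bounded by a constant.
By~\eqref{enlarge}, the transform of~$\Delta$ is at most
$C\exp(-\ell(|\alpha|^2+|\beta|^2)/2)$ in modulus. If moreover
$|\alpha|,|\beta|\le1$, then \eqref{cauchy} holds with $C_g\le CT$. Summing
it from $n=\ell$ on and using Lemma~\ref{l_exp}, we see that the transform
is negligible for such $\alpha,\beta$. Fourier inversion along the edges of
the strip now bounds $|\Delta(r,s)|$ by a negligible multiple of
$e^{-(|r|+|s|)/T^2}$.

The operators $U_s$ and $U_r^{-1}$ agree on functions of $r-s$. Therefore
$\int_\R\Delta(r-v,s-v)\,dv=0$, and
\[
 U_s\hat N-U_r^{-1}N=\int_0^\infty\Delta(r-v,s-v)\,dv
 =-\int_{-\infty}^0\Delta(r-v,s-v)\,dv .
\]
Using the first integral when $r+s\le0$ and the second otherwise, we
get~\eqref{intertwine}.

\step{3}{An interpolation between the two capacities.}
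For $r>0$, start a Bessel process~$R$ from $R(x)=r$ in both directions, and
put
\[
 F(x,r)=r\,\IP\big[R>\hat g\text{ on }(-\infty,x]\big],\qquad
 H(x,r)=r\,\IP\big[R>g\text{ on }[x,\infty)\big].
\]
Extend both as odd functions of~$r$. They are nondecreasing in~$r$ and
bounded in modulus by~$|r|$. The Bessel process is the Doob transform, by
the function~$r$, of Brownian motion killed at~$0$. So in a gap
\[
 \partial_xF=\partial_r^2F,\qquad \partial_xH=-\partial_r^2H,
\]
and $F-r$ and $H-r$ are Schwartz functions of~$r$. For $x$ in a gap we also
have $F(x,\cdot)=P_\ell F(x-\ell,\cdot)$, so $|UF(x,r)|\le T(1+|r|)$
by~\eqref{kernel}. For such~$x$, define
\[
 J(x)=\int_0^\infty\big(r^2-UF(x,r)\,H(x,r)\big)\,dr .
\]

In the leftmost gap $UF=F=r$, so $J=\Capa(g)$. In the rightmost gap $H=r$.
Put $\Phi=r-F$. We have $U-1=\frac13\int_0^1\partial^3U^t\,dt$, and
$\int_0^\infty rf'''\,dr=f'(0)$ for Schwartz functions~$f$. So in that gap
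\[
 J(x)=\int_0^\infty r\,U\Phi(x,r)\,dr
 =\IE\Capa(\hat g)+\frac13\int_0^1\partial_rU^t\Phi(x,0)\,dt .
\]
The last term tends to~$0$ as $x\to\infty$, because $\Phi$ solves the heat
equation. Thus $J$ goes from $\Capa(g)$ to $\IE\Capa(\hat g)$.

\step{4}{$J$ is almost unchanged across a zone $[a,b]$.}
Each point of the zone is within $2\ell$ of a point where $g$ and $\hat g$
are at least~$A/2$. So a Brownian path that stays above either profile, and
is nonpositive somewhere in the zone, must oscillate by $A/2$ over a
length~$2\ell$. This has probability at most $CTe^{-cA^2/\ell}$. If the
path starts from a large~$|r|$, it must also travel a distance~$|r|$. By
H\"older's inequality, we may thus ignore the killing at~$0$ inside the
zone. In particular,
\begin{equation}\label{crossH}
 H(a,r)\mathbf 1\{r>0\}\approx\int_0^\infty N(r,s)H(b,s)\,ds
 \qquad(r\in\R).
\end{equation}

Likewise, the part of $F(b-\ell,\cdot)$ on $(0,\infty)$ agrees, up
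to~$\approx$, with the image of $F(a,\cdot)$ under Brownian motion killed
only by~$\hat g_i$. Here we use the independence of the pieces. Since
$\hat g(b-2\ell)\ge A/2$, we have
\begin{equation}\label{small}
 F(b-\ell,A/4)\approx0 .
\end{equation}
By \eqref{kernel} and~\eqref{small}, the image under $UP_\ell$ of the part
of $F(b-\ell,\cdot)$ on $(-\infty,0)$ is $\approx0$ on $(0,\infty)$.
Applying $UP_\ell$ to $F(b-\ell,\cdot)$ and then using~\eqref{intertwine},
we obtain for $s>0$
\begin{equation}\label{crossF}
 UF(b,s)\approx\int_\R F(a,r)\,U_s\hat N(r,s)\,dr
 \approx\int_\R UF(a,r)\,N(r,s)\,dr .
\end{equation}
From \eqref{crossH} and~\eqref{crossF}, $J(b)-J(a)$ differs negligibly from
\[
 \lim_{\rho\to\infty}\int_\R dr\int_0^\infty ds\;UF(a,r)\,N(r,s)\,H(b,s)
 \big(\mathbf 1\{r<\rho\}-\mathbf 1\{s<\rho\}\big).
\]
For large $r$ and~$s$, the product of the first three factors is $rs$ times
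the heat kernel, up to rapidly decreasing errors. This is symmetric in
$(r,s)$, while the last factor is antisymmetric. So the limit is~$0$, and
$J(b)\approx J(a)$.

\step{5}{$J$ decreases in the gaps.}
In a gap, integration by parts and $H(x,0)=0$ give
\[
 J'(x)=-UF(x,0)\,\chi(x),\qquad \chi(x)=\partial_rH(x,0).
\]
Here $\chi(x)$ is the probability that a Bessel process started from~$0$
at~$x$ stays above~$g$ to the right of~$x$. So $0\le\chi\le1$. By
monotonicity in the initial value, $\chi$ is nonincreasing in each gap.

Since $F$ is odd, only the part $(U-U^{-1})/2$ of~$U$ contributes to
$UF(x,0)$. This part equals $\frac16\int_{-1}^1\partial^3U^t\,dt$. By the
heat equation,
\[
 UF(x,0)=\varphi'(x),\qquad
 \varphi(x)=\frac16\int_{-1}^1U^t\partial_rF(x,0)\,dt .
\]
If $b$ is the left end of the gap, then
\[
 \varphi(x)=\frac16\int_{-1}^1dt\int_\R k_{x-b+\ell,\,t}(-r)\,F(b-\ell,dr),
\]
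and $F(b-\ell,dr)$ is a positive measure. By~\eqref{kernel}, the negative
part of~$\varphi$ is negligible. By \eqref{kernel} and~\eqref{small},
$\varphi(b)\approx0$. Hence, for a bounded gap $[b,a']$,
\[
 J(a')-J(b)=\varphi(b)\chi(b)-\varphi(a')\chi(a')+\int_b^{a'}\varphi\,d\chi
\]
is bounded above by a negligible quantity. In the rightmost gap $\chi=1$
and $\varphi(x)\to1/3$, so $J(\infty)-J(b)\approx-1/3$.

Summing over the zones and gaps, we see that $\IE\Capa(\hat g)-\Capa(g)$ is
at most $-1/3$ plus a negligible quantity. With Step~1, this proves the
theorem. \qed

\subsection{Proof of Theorem~\ref{landscape}.}

\step{1}{The upper bound.}
Let $n$ be large, $T=2^{2n}$ and $A=\ln^4T$. Let $g_0=A+1$, with support
$[-1,1]$. Define $g_{t+1}(y)$ as $\max_x\{g_t(x)+\LL(x,t;y,t+1)\}$ if this
is at least~$A$, and as $-\infty$ otherwise. Then $g_t$ has nonempty support
exactly on~$\EE_t$.

If $\Xi\le\ln T$ and $t\le T$, then by (L2) the support of $g_t$ lies in
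$[-T,T]$ and $g_t\le T$. Also by~(L2), the moments of $\Capa(g_{t+1})$ are
at most polynomial in~$T$. So the event that $g_t$ violates these bounds
contributes negligibly to $\IE\Capa(g_{t+1})$. Applying
Theorem~\ref{capacity} conditionally on~$g_t$, we get
\[
 \IE\Capa(g_{t+1})\le\IE\Capa(g_t)-\tfrac14p(t)+T^{-3}\qquad(t<T).
\]
Put $a_j=2^jp(2^j)$. Summation over $2^n\le t<T$ gives
\begin{equation}\label{tail}
 \sum_{n<j\le2n}a_j\le8\,\IE\Capa(g_{2^n})+8T^{-2}.
\end{equation}

To bound the right side, put
\[
 \Gamma_j=2^{-j/3}\max_y\big\{g_{2^j}(y)-A+|y|^{1/2}\big\}
\]
on $\EE_{2^j}$, and $\Gamma_j=0$ otherwise. This variable does not depend
on~$A$. By Brownian scaling, the constant~$r$ on $[-r^2,r^2]$ has capacity
$Cr^3$. Since $A^3\le2^n$,
\[
 \IE\Capa(g_{2^n})\le C2^n\big(p(2^n)+\IE\Gamma_n^9\big).
\]
The support of $g_{2^j}$ lies in $\{|x|\le2^{2j/3}\Gamma_j^2\}$. Apply (L2)
to the landscape between the times $2^j$ and~$2^{j+1}$, rescaled to unit
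time. This gives
\[
 \Gamma_{j+1}\le2^{-1/3}\Gamma_j+\xi\ln^2(2+\Gamma_j)\,\mathbf 1_{\EE_{2^j}},
\]
where $\xi$ is independent of the past and has a fixed law with all moments
finite. Hence $\IE\Gamma_{j+1}^9\le\frac14\IE\Gamma_j^9+Cp(2^j)$. It follows
that
\[
 \IE\Capa(g_{2^n})\le Cb_n,\qquad\text{where}\quad
 b_n=\sum_{j=0}^n2^{-(n-j)}a_j .
\]

As $b_n\ge2^{-n}p(1)$, the last term of~\eqref{tail} is also at most $Cb_n$.
So there is a constant~$C_1$ such that, for all large~$n$,
\[
 \sum_{n<j\le2n}b_j\le b_n+2\sum_{n<j\le2n}a_j\le C_1b_n .
\]
Consequently, one of the $\lceil2C_1\rceil$ indices following~$n$ satisfies
$b_j\le b_n/2$. By iteration, $b_j$ decays exponentially along a sequence
with bounded gaps. Since $2^jp(2^j)\le b_j$ and $p$ is nonincreasing,
$p(T)\le T^{-1-c}$ for all large~$T$.

\step{2}{A geodesic contains many starting points of good chains.}
Fix a small $\eta>0$ and put $T'=\lceil T^{1+\eta}\rceil$. Take a chain with
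$x_0=x_{T'}=0$ and $S_{T'}=\LL(0,0;0,T')$. Then $x_j$ maximizes
\begin{equation}\label{sum}
 y\mapsto\LL(0,0;y,j)+\LL(y,j;0,T').
\end{equation}
With probability at least~$c$, we have $S_{T'}\ge T'^{1/3}$ and
$\Xi\le\ln T$. On this event (L2) gives
\[
 |x_j|\le T'^{2/3}\ln^2T,\qquad S_k-S_j\le(k-j)^{1/3}\ln^4T\quad(j<k).
\]
So $\min_{k\ge j}S_k$ grows by at least $T'^{1/3}/2$ as $j$ goes from~$T$ to
$T'-T$. It can grow between $j$ and $j+1$ only if it equals~$S_j$, and then
by at most $\ln^4T$. Hence at least $T^{1/3}$ times $j\in[T,T'-T]$ satisfy
$S_k\ge S_j$ for all $k\ge j$.

For integers $i,j$, let $\EE^{i,j}$ be the translate of~$\EE_T$ to
position~$i$ and time~$j$. Let $B^{i,j}$ be the event that \eqref{sum} has a
maximizer in $[i-1,i+1]$. We have shown that
\begin{equation}\label{count}
 cT^{1/3}\le\sum_{T\le j\le T'-T}\ \sum_{|i|\le T'^{2/3}\ln^2T}
 \IP[\EE^{i,j}\cap B^{i,j}].
\end{equation}

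\step{3}{The lower bound.}
Let $W_0,\ldots,W_q$ be independent Brownian motions started from~$0$. The
pursuit exponent~$\gamma_q$ of~\cite{BG} is given by
\[
 \IP[W_0+W_k\le1\text{ on }[0,t]\text{ for }k=1,\ldots,q]\sim c_qt^{-\gamma_q}.
\]
It is known that $\gamma_q>1$ for $q\ge5$~\cite{LS}, and also for
$q=4$~\cite{RT}. Fix such a~$q$.

Let $Q$ be the conditional probability of $B^{i,j}$ given the landscape
after time~$j$. That part of the landscape determines $\EE^{i,j}$. By
H\"older's inequality,
\[
 \IP[\EE^{i,j}\cap B^{i,j}]\le p(T)^{1-1/q}(\IE Q^q)^{1/q}.
\]
Take $q$ independent copies of the first term of~\eqref{sum}, and add the
same second term to each. Then $\IE Q^q$ is the probability that all $q$
sums have a maximizer in $[i-1,i+1]$.

Put $\rho=T^{2/3-2\eta}$. By stationarity of the Airy$_2$ process, the
increments of each term on $[i-\rho,i+\rho]$ are those of a rescaled copy
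of the process in~(L4), plus a linear function. Its slope is at most
$T^{-1/3+\eta}=\rho^{-1/2}$ in modulus. By (L4) and Girsanov's formula, the
joint law of these increments has a density, with respect to $q+1$
independent Brownian motions, that is bounded in every~$L^p$ uniformly in
$i,j,T$.

Outside an event of negligible probability, a Brownian sum $W_0+W_k$ is at
most $\ln T$ on $[-1,1]$. If its maximum over $[-\rho,\rho]$ is attained in
$[-1,1]$, it then stays below $\ln T$ on both sides of~$0$. The two sides
are independent, so $\IE Q^q\le\rho^{-2\gamma_q+o(1)}$. Insert this
in~\eqref{count} and let $\eta\to0$. We get
\[
 \limsup_{T\to\infty}\frac{-\ln p(T)}{\ln T}
 \le\frac43\cdot\frac{q-\gamma_q}{q-1}<\frac43 .
\]
\qed

\subsection{Proof of Theorems~\ref{main} and~\ref{quenched}.}
We need two lemmas on the lattice model. The first uses the device of
prolonging a path at both ends, familiar from~\cite{BSSly}.

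\begin{lem}\label{l_sup}
Let $\tau$ be a large integer and $I$ an interval of length $\tau^{2/3}$.
For $r\ge0$,
\[
 \IP\Big[\max_{z,y}\Big\{\ln Z(z,y)+\frac{c(x(y)-x(z))^2}{\tau}\Big\}
 \ge r\tau^{1/3}\Big]\le Ce^{-cr},
\]
where the maximum is over $t(z)=0$, $x(z)\in I$ and $0\le t(y)\le\tau$. The
same holds for the maximum over $t(y)=\tau$, $x(y)\in I$ and
$0\le t(z)\le\tau$.
\end{lem}

\noindent\emph{Proof.} For an integer $|q|\le\tau^{1/3}$, let $B_q$ be the
event that $\ln Z(z,y)\ge(r-c'q^2)\tau^{1/3}$ for some admissible pair with
$x(y)\in I+q\tau^{2/3}$. On~$B_q$, choose such a pair with $t(y)$ minimal,
breaking ties by a fixed rule. This choice reveals only the weights at
levels in $[0,t(y))$.

Fix sites $o,o'$ at levels $-4\tau$ and $5\tau$, with $x(o)\in I$ and
$x(o')\in I+q\tau^{2/3}$. By~(U1), with conditional probability at
least~$1/2$, both $\ln Z(o,z)$ and $\ln Z(y,o')$ exceed $-C\tau^{1/3}$. Then
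$\ln Z(o,o')\ge(r-c'q^2-2C)\tau^{1/3}$. If $c'$ is small, (U1) gives
$\IP[B_q]\le Ce^{-c(r+q^2)}$, and we sum over~$q$. For the second maximum,
reveal the levels in decreasing order. \qed

Let $u_n(z)$ be the quenched probability that a particle at~$z$ has a
descendant at level~$n$, with $u_n(z)=1$ if $t(z)\ge n$. For sites
$0=y_0\le y_1\le\cdots\le y_k$, ordered coordinatewise, write $t_i=t(y_i)$
and
\[
 S_i=\sum_{j=1}^i\ln Z(y_{j-1},y_j),\qquad
 D_i=\max\{\ln Z(z,y_i):t_{i-1}\le t(z)\le t_i\}.
\]

\begin{lem}\label{l_second}
If $\eps\ge0$, then
\[
 \frac1{u_n(0)}\le\frac{e^{-S_k-\eps t_k}}{u_n(y_k)}
 +K\sum_{i=1}^k(t_i-t_{i-1})\,e^{D_i-S_i-\eps t_{i-1}} .
\]
\end{lem}

\noindent\emph{Proof.} Apply the second moment inequality to the number of
children that have a descendant at level~$n$. By Condition~M,
\[
 \frac1{u_n(z)}\le K+\frac1{\lambda Y_z\big(u_n(z+e_1)+u_n(z+e_2)\big)} .
\]
This also holds when $t(z)\ge n$, since $K\ge1$. Let
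$f(z)=e^{\eps(t_i-t(z))}Z(z,y_i)$. For $t(z)<t_i$ we have
$f(z)=\lambda Y_z(f(z+e_1)+f(z+e_2))$, and so
\[
 \frac{f(z)}{u_n(z)}\le Kf(z)+\max_{j=1,2}\frac{f(z+e_j)}{u_n(z+e_j)} .
\]
By iteration,
\[
 \frac{f(y_{i-1})}{u_n(y_{i-1})}
 \le\frac1{u_n(y_i)}+K(t_i-t_{i-1})\,e^{D_i+\eps(t_i-t_{i-1})}.
\]
Multiply by $e^{-S_i-\eps t_i}$ and sum over~$i$. \qed

Let $\delta_-\le\delta_+$ be the lower and upper limits of
$-\ln p(T)/\ln T$. By Theorem~\ref{landscape}, both lie in $(1,4/3)$. We use
the notation~\eqref{regimes}. Below, $s\in(0,1)$ and a small $\eta>0$ are
fixed first. Then $T$ is taken large, with $\ell=\lceil\ln^2T\rceil$, and
finally $\nu\to\infty$.

\step{1}{A lower bound in typical environments.}
Take $y_i=(2^{i-1},2^{i-1})$ for $i\ge1$. By (U1), Lemma~\ref{l_sup} and the
Borel-Cantelli lemma,
\[
 \Theta=\sup_{i\ge1}\frac{\max(D_i,|S_i|)}{i\,2^{i/3}}<\infty\quad\text{a.s.}
\]
Lemma~\ref{l_second}, with $k=\lceil\log_2n\rceil$, gives
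\[
 \frac1{u_n(0)}\le2K\sum_{i=1}^k2^i\exp\big(2\Theta\,i\,2^{i/3}-\eps t_{i-1}\big).
\]
If $\eps>0$, the full series converges, which proves survival for
$\IP$-a.a.~$\omega$. Moreover, as $\eps\downarrow0$, the terms with
$2^i\ge\nu\ln^2\nu$ have total $o(1)$. In both regimes we therefore get
\begin{equation}\label{typical}
 \IP\big[u\ge\exp(-\nu^{1/3}\ln^2\nu)\big]\to1 .
\end{equation}

\step{2}{The upper bound.}
We prove that
\begin{equation}\label{upper}
 \IP\big[u\ge\exp(-\nu^{s/3})\big]\le\nu^{-(1-s)\delta_++o(1)} .
\end{equation}
Put $n_0=2\lceil\nu^{s+\eta}\rceil$, $\tau_i=\ell^6n_i$ and
$n_{i+1}=n_i+T\tau_i$. Let $m$ be maximal with $n_m\le\nu^{1-\eta}$, so that
\[
 m=\frac{(1-s-2\eta+o(1))\ln\nu}{\ln(1+T\ell^6)} .
\]
For $0\le i<m$, \emph{block}~$i$ consists of the levels $n_i+j\tau_i$,
$0\le j\le T$. A \emph{route} is an increasing sequence of sites that starts
at~$0$ and has one site at each of these levels. For a site~$y$ of a route,
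let $S(y)$ be the sum of $\ln Z$ over consecutive sites up to~$y$.

The quenched probability that some line of descent follows a given route is
at most $\min_ye^{S(y)+\eps t(y)}$. There are $e^{O(\ln^2\nu)}$ routes, and
$\eps\le\nu^{-2/3}$. So, if $u\ge\exp(-\nu^{s/3})$, some route satisfies
\begin{equation}\label{route}
 S(y)\ge-2\nu^{s/3}-\nu^{-2/3}t(y)=-o\big(t(y)^{1/3}\big),
\end{equation}
uniformly over its sites $y\ne0$.

For a small constant~$c_1$, let $G_i$ be the positive part of
\[
 n_i^{-1/3}\max\Big\{\ln Z(z,y)+\frac{c_1x(y)^2}{n_i}-\frac{c_1x(z)^2}{n_{i-1}}:\
 t(z)=n_{i-1}\le t(y)\le n_i\Big\}.
\]
For $i=0$, take $z=0$ and omit the last term. Since $n_{i-1}\le n_i/4$, the
two quadratic terms together are at most
$2c_1\big((x(y)-x(z))^2-x(z)^2\big)/n_i$. By Lemma~\ref{l_sup}, the $G_i$
have exponential tails, uniformly in $i$ and~$T$. They are independent. For
a site~$y$ of a route with $n_{i-1}<t(y)\le n_i$ (where $n_{-1}=0$),
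supermultiplicativity of~$Z$ gives
\begin{equation}\label{capital}
 S(y)+\frac{c_1x(y)^2}{n_i}\le\sum_{j\le i}G_jn_j^{1/3}=:\bar G_i\,n_i^{1/3}.
\end{equation}

Call block~$i$ \emph{regular} if $\bar G_i,\bar G_{i+1}\le\ell$. As
$\sum\bar G_i\le2\sum G_i$, at most $4\ell^{-1}\sum_{i\le m}G_i$ blocks are
not regular. The probability that this number exceeds $\eta m$ is at most
$C^{m+1}e^{-c\eta\ell m}\le T^{-2m}$.

Suppose that block~$i$ is regular and that a route satisfies~\eqref{route}.
By~\eqref{capital}, its site at level~$n_i$ has $S\le\ell n_i^{1/3}$ and
$|x|\le C\ell^{1/2}n_i^{2/3}$. Its other sites in the block have
$|x|\le C\ell^{1/2}n_{i+1}^{2/3}$. Hence the following event~$B_i$ occurs:
there are sites at the levels of block~$i$, the first with
$|x|\le\sigma_{\tau_i}$ and all with $|x|\le T\sigma_{\tau_i}$, along which
the partial sums of $\ln Z$ are at least $-h_{\tau_i}$.

The events $B_i$ are independent. By (U2) and compactness,
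$\IP[B_i]\le2p(T)$ for large~$\nu$. So the left side of~\eqref{upper} is at
most
\[
 2^m\big(2p(T)\big)^{(1-\eta)m}+T^{-2m}.
\]
Let $T\to\infty$ along a sequence that realizes~$\delta_+$, and then let
$\eta\to0$. This proves~\eqref{upper}. The argument also applies to
$u=u_\nu(0)$ for any $\eps\le0$, so the process dies out when
$\lambda\le\lambda_c$.

\step{3}{A chain that survives also climbs.}
Put $\Lambda=T^{1/3-\eta}$. We claim that, with probability at least
$p(T)/2$, the event $\EE_T$ is realized by a chain with $\max|x_j|\le T$ and
$\max S_j\ge2\Lambda$.

If $\Xi\le\ln T$, every chain realizing~$\EE_T$ has
$\max|x_j|\le T^{2/3}\ln^2T$. Suppose that such a chain has all its partial
sums in $[-1,2\Lambda]$. Put
\[
 k=\lceil4/\eta\rceil,\qquad \tau=\lceil(2\Lambda+1)^3\rceil,\qquad
 L=\lfloor T/(k\tau)\rfloor=T^{3\eta+o(1)}.
\]
Consider $k$ consecutive time intervals of length~$L\tau$, and keep only the
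times that are multiples of~$\tau$. By~(L1), this can only increase the
sums. In each interval we obtain a chain of $L$ steps of duration~$\tau$,
with partial sums at least $-\tau^{1/3}$, which starts in
$\{|x|\le T^{2/3}\ln^2T\}$.

By scaling and a union bound over the starting point, such a chain exists
in a given interval with probability at most $C(kL)^{2/3}p(L)\ln^2T$. By
Theorem~\ref{landscape}, this is at most $L^{-1/4}$. The intervals are
independent, and $L^{-k/4}\le T^{-2}=o(p(T))$. This proves the claim.

\step{4}{The lower bound.}
For even~$\tau$, let $E_\tau$ be the event that there are $k\le T+1$ and
sites $0=y_0\le\cdots\le y_k$, with $t(y_i)=i\tau$, such that
\[
 S_i-D_i\ge-2\ell h_\tau\quad(1\le i\le k),\qquad S_k\ge\Lambda h_\tau .
\]
We claim that $\IP[E_\tau]\ge p(T)/8$ for all even $\tau\ge\tau_*(T)$.

By Step~3 and~(U2), with probability at least $p(T)/3$ there are sites
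$y_1,\ldots,y_k$ at these levels with the following properties. They
satisfy $|x(y_1)|\le2\sigma_\tau$ and $|x(y_i)|\le2T\sigma_\tau$. The
partial sums counted from~$y_1$ are at least $-2h_\tau$, and the last one
is at least $(2\Lambda-1)h_\tau$. These sites can be chosen independently
of the weights below level~$\tau$. So by (U1), $\ln Z(0,y_1)\ge-Ch_\tau$
with conditional probability at least~$1/2$. Finally, by Lemma~\ref{l_sup},
all the possible values of the $D_i$ are at most $\ell h_\tau$, except with
probability $CT^2e^{-c\ell}$. The claim follows.

Now put $\rho=\lfloor(\Lambda/(3\ell))^3\rfloor=T^{1-3\eta+o(1)}$, and
redefine $\tau_j=\rho^j\tau_0$ for an even $\tau_0\ge\tau_*$. Then
$\Lambda h_{\tau_j}\ge3\ell h_{\tau_{j+1}}$. Let $m$ be minimal with
$\tau_m\ge\nu^{1+\eta}$.

If $E_{\tau_0}$ occurs, choose a witness with $k$ minimal. This reveals only
the environment below the level of its last site. From that site, try the
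translate of~$E_{\tau_1}$, and so on. The first $m$ attempts all succeed
with probability at least $(p(T)/8)^m$. Along the concatenated sequence,
$S_i-D_i\ge\ell h_{\tau_j}$ during attempt $j\ge1$, and the final sum is at
least $3\ell h_{\tau_m}\ge\nu^{1/3}\ln^2\nu$.

Apply \eqref{typical} at the final site. With conditional probability at
least~$1/2$, the first term on the right in Lemma~\ref{l_second} is at
most~$1$. (Take $n=\nu$ in the critical regime, and let $n\to\infty$ in the
other.) In that case
\[
 \frac1u\le1+K(T+1)\Big(\tau_0e^{2\ell h_{\tau_0}}
 +\sum_{j\ge1}\tau_je^{-\ell h_{\tau_j}}\Big)\le\exp\big(C_T\tau_0^{1/3}\big).
\]
We have shown that
\[
 \IP\big[u\ge\exp(-C_T\tau_0^{1/3})\big]\ge\frac12\Big(\frac{p(T)}8\Big)^m,
 \qquad m\le1+\frac{\ln(\nu^{1+\eta}/\tau_0)}{\ln\rho}.
\]
Use this once with $\tau_0$ fixed and once with
$\tau_0=2\lceil\nu^{s-\eta}\rceil$. Let $T\to\infty$ along a sequence that
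realizes~$\delta_-$, and then let $\eta\to0$. We obtain
\begin{equation}\label{lower}
 \IE u\ge\nu^{-\delta_-+o(1)},\qquad
 \IP\big[u\ge\exp(-\nu^{s/3})\big]\ge\nu^{-(1-s)\delta_-+o(1)} .
\end{equation}

\step{5}{Conclusion.}
Comparing \eqref{upper} with~\eqref{lower} shows that $\delta_-=\delta_+$.
Call this number~$\delta$. It depends only on~$\LL$ and lies in $(1,4/3)$.
Theorem~\ref{quenched} now follows from \eqref{typical}, \eqref{upper}
and~\eqref{lower}. Next, \eqref{upper} gives
\[
 \IE u\le\exp(-\nu^{s/3})+\nu^{-(1-s)\delta+o(1)} .
\]
Letting $s\to0$ and using~\eqref{lower}, we get $\IE u=\nu^{-\delta+o(1)}$.
This gives both asymptotics of Theorem~\ref{main}. At $\lambda_c$, the
annealed mean of the extinction time is $\sum_{n\ge0}\IE\,\Po[\ZZ_n>0]$,
which is finite because $\delta>1$. \qed

\end{document}
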